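\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ax}{\mathbb{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\title{Noncollapsed translators and their tip curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we study to what extent a noncollapsed translator of mean curvature flow in $\R^{n+1}$ is determined by its second fundamental form at the tip. We prove, in every dimension, that this form always determines the symmetry group, and that it determines the translator itself if it has at most two distinct nonzero eigenvalues. This settles the uniqueness problem for the Hoffman-Ilmanen-Mart\'in-White family for all three-convex noncollapsed translators, and for all noncollapsed translators of cohomogeneity two. Previously, uniqueness was known in $\R^4$, as an application of a Fredholm theory for the linearized equation.

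The new idea is to approximate by Dirichlet problems over truncated balls. The difference of two such solutions is monotone along the boundary, which rules out critical points at all levels simultaneously, and this information survives in the limit.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Near a singularity, a mean-convex mean curvature flow is modelled on an ancient noncollapsed flow \cite{White_size,White_nature,Andrews,HK}. Here, noncollapsed means that $H>0$ and that every point is touched from both sides by balls of radius $\alpha/H$, for a fixed $\alpha>0$. These models have been classified in $\R^3$ by Brendle-Choi \cite{BC} and Angenent-Daskalopoulos-Sesum \cite{ADS}, in $\R^4$ by Choi-Haslhofer \cite{CH}, who completed a program that includes \cite{CHH_translator,CDDHS}, and in all dimensions by Bamler-Lai \cite{BL1,BL2}; see also \cite{CDZ}. Up to Euclidean factors, every nonflat model is a round sphere, an ancient oval, or a translator.\\

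Up to rigid motion and scaling, a nonflat noncollapsed translator in $\R^{n+1}$ is the graph of a convex function $u:\R^n\to\R$ that solves
\begin{equation}\label{eq_trans}
\Delta u-\frac{D^2u(Du,Du)}{1+|Du|^2}=1,
\end{equation}
and satisfies $u(0)=0$ and $Du(0)=0$. We denote by $\cS$ the space of these normalized noncollapsed solutions, with the topology of locally smooth convergence. The origin is called the tip. The second fundamental form at the tip is $D^2u(0)$, which is a nonnegative matrix of trace one.

Wang discovered that for $n\geq 3$ strictly convex entire solutions need not be rotationally symmetric \cite{Wang}. Hoffman-Ilmanen-Mart\'in-White then constructed translators with prescribed principal curvatures at the tip \cite{HIMW}. Since their examples are subsequential limits of solutions over large ellipsoids, the construction leaves open whether these curvatures determine the translator. The classification of Bamler-Lai does not decide this either, because their parameter is read off from the asymptotics at infinity. In $\R^4$, the problem has been solved by Choi-Haslhofer-Hershkovits in two stages. They first showed that the translators form an arc along which the tip curvature is weakly monotone \cite{CHH_translator}. They later developed a Fredholm theory for the linearized equation, and used it to show that the tip curvature is analytic, and hence strictly monotone \cite{CHH_linearized}.\\

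Our first theorem says that all failure of symmetry is already visible at second order at the tip.

\begin{theorem}[symmetry]\label{thm_sym}
Let $n\geq 2$ and $u\in\cS$. An orthogonal transformation of $\R^n$ preserves $u$ if and only if it preserves $D^2u(0)$. Moreover, the largest eigenvalue of $D^2u(0)$ has multiplicity at least two.
\end{theorem}

In particular, a noncollapsed translator with an umbilic tip is the round bowl. The examples of \cite{HIMW} have the symmetries of their tip by construction. The point of Theorem \ref{thm_sym} (symmetry) is that it applies to every noncollapsed translator. Our main result is the following.

\begin{theorem}[uniqueness]\label{thm_uniq}
Let $n\geq 2$ and $u,\tilde u\in\cS$. If $D^2u(0)=D^2\tilde u(0)$, and if this matrix has at most two distinct nonzero eigenvalues, then $u=\tilde u$.
\end{theorem}

We will deduce this from a global comparison result. Given $l\geq 1$ and $m\geq 2$ with $l+m=n$, write $\R^n=\R^l\times\R^m$ and $\kappa(u)=u_{11}(0)$, and set
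\begin{equation}
\cS^{l,m}=\big\{u\in\cS\,:\, u \textrm{ is } \mathrm{O}_l\times \mathrm{O}_m\textrm{-invariant and } \kappa(u)\leq 1/n\big\}.
\end{equation}

\begin{theorem}[comparison]\label{thm_comp}
The map $\kappa:\cS^{l,m}\to[0,1/n]$ is a homeomorphism. If $u,\tilde u\in\cS^{l,m}$ and $\kappa(u)<\kappa(\tilde u)$, then
\begin{equation}
Du(x)\neq D\tilde u(x)\qquad\textrm{for all } x\neq 0.
\end{equation}
Moreover, $\tilde u-u$ is strictly increasing along the rays from the origin in $\R^l\times\{0\}$, and strictly decreasing along those in $\{0\}\times\R^m$.
\end{theorem}

Thus, at every height both semi-axes of the level set are strictly monotone along the family, and either one of them determines the translator. Next, recall that a hypersurface is uniformly three-convex if the sum of its three smallest principal curvatures is at least $\beta H$ for some $\beta>0$.

\begin{corollary}[three-convex translators]\label{cor_three}
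For every $n\geq 3$, a nonflat uniformly three-convex noncollapsed translator in $\R^{n+1}$ belongs, up to rigid motion and scaling, to $\cS^{1,n-1}$. It is thus uniquely determined by its smallest principal curvature at the tip, $\kappa\in[0,1/n]$.
\end{corollary}

For $n=3$ three-convexity is automatic, and we recover the uniqueness statement of \cite{CHH_linearized} without any linear theory.

These results fall short of a complete solution of the uniqueness problem. The case of three or more distinct nonzero tip curvatures, which first occurs in $\R^5$, remains open, since our argument for counting critical points is two-dimensional. We also stress that our proofs build on the classification of Bamler-Lai, and do not give a new proof of it.

\subsection{Outline of the proofs}

To prove the symmetry theorem, we show that the Jacobi fields $x_iu_j-x_ju_i$ do not change sign in a quadrant. Such a field cannot vanish to order higher than two at the tip, unless it vanishes identically. For the flow of an ellipsoid the sign condition follows from the maximum principle. We use the Poincar\'e-Miranda theorem to show that every ancient oval is a limit of flows of ellipsoids, and then pass from ovals to translators. Ellipsoids have been used to construct ovals by White \cite{White_nature} and Du-Haslhofer \cite{DH}, and a topological argument that realizes all values of the asymptotic invariant appears in \cite{BL1}.

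To prove the comparison theorem, we work in the quadrant $\R^n/(\mathrm{O}_l\times\mathrm{O}_m)$. Rad\'o's classical argument bounds the number of saddles of a solution on a given level by the number of times that this level is crossed on the boundary; see e.g. \cite{Alessandrini}. Arguments of this type have been applied to translators in \cite{HIMW,CHH_translator}. For two solutions of equal depth over ellipsoids, one controls a single level of their difference. This does not prevent saddles on nearby levels from merging with the tip in the limit. We instead use the truncated balls
\begin{equation}\label{eq_trunc}
\Omega_{a,b}=\big\{x=(x',x'')\in\R^l\times\R^m\,:\, |x|<a,\ |x''|<b\big\}.
\end{equation}
In the quadrant, their boundary consists of a circular arc and a horizontal segment, and the solutions are monotone along all such arcs and segments. Hence, the difference of two solutions over non-nested domains is monotone along the entire boundary of the intersection. Its only critical point is therefore a nondegenerate saddle at the origin. As in Hurwitz's theorem in complex analysis, this property passes to nonconstant limits.

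\bigskip

\noindent\textbf{Structure of the paper.} Section \ref{sec_prel} records the results that we use. In Section \ref{sec_sym}, we approximate by ellipsoids and prove the symmetry theorem. In Section \ref{sec_trunc}, we show that every element of $\cS^{l,m}$ is a limit of solutions over truncated balls. In Section \ref{sec_crit}, we count critical points and conclude.

\section{Notation and preliminaries}\label{sec_prel}

Solutions of \eqref{eq_trans} are real analytic, and by the interior gradient estimate \cite{ES3} locally bounded families of solutions are precompact in $C^\infty_{\mathrm{loc}}$. The difference of two solutions satisfies a linear elliptic equation without zeroth order term. The same is true for $u_i$ and $x_iu_j-x_ju_i$, which solve the linearization of \eqref{eq_trans}. For $d\geq 2$ we denote by $B_d(|x|)$ the bowl, i.e. the radial solution on $\R^d$ that vanishes at the origin. Every radial solution on a ball agrees with it up to a constant, and by \cite{CSS} we have
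\begin{equation}\label{eq_bowl}
\lim_{r\to\infty} r^{-2}B_d(r)=\frac{1}{2(d-1)}.
\end{equation}
By the strong maximum principle for the second fundamental form, every $u\in\cS$ is invariant under translations along $\ker D^2u(0)$, and has positive definite Hessian on the orthogonal complement.\\

We will use the following facts about noncollapsed flows. Noncollapsing is preserved by the flow of closed hypersurfaces \cite{Andrews}. By \cite{HK}, a sequence of $\alpha$-noncollapsed flows through the space-time origin, defined on larger and larger parabolic balls, subconverges to a convex ancient $\alpha$-noncollapsed flow, and the convergence is smooth before the extinction time of the limit. The tangent flow at $-\infty$ of a nonflat ancient noncollapsed flow is a round shrinking $\R^k\times S^{n-k}$ of multiplicity one, where $0\leq k\leq n-1$. Such a tangent flow is unique \cite{CM_uniq}. We call the subspace $\R^k$ its axis, and denote it by $\Ax$. For $u\in\cS$ we have $e_{n+1}\in\Ax$, so $\Ax^\perp$ is a subspace of $\R^n$ of dimension at least two.

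The next statement collects \cite[Theorems 1.2--1.4, 1.6 and 1.9]{BL2} and the properties of the invariant $Q$ from \cite[Section 1.3]{BL1}. Equivariance is built into the definition of $Q$, which is given in terms of the quadratic mode of the rescaled flow.

\begin{theorem}[Bamler-Lai]\label{thm_BL}
Let $\Ax\subset\R^{n+1}$ be a subspace of dimension $k\in\{1,\ldots,n-1\}$. Every ancient flow $\cM$ whose tangent flow at $-\infty$ is the multiplicity-one cylinder with axis $\Ax$ is convex and noncollapsed. After a translation in space-time it is $\mathrm{O}(\Ax^\perp)$-invariant, and it is either a \emph{centered oval}, which becomes extinct at time $0$ at a set containing the origin, or a \emph{centered translator}, whose velocity equals its mean curvature vector at the space-time origin. Moreover, there is a nonnegative symmetric endomorphism $Q(\cM)$ of $\Ax$ with the following properties.
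\begin{enumerate}[(i)]
\item $Q$ is invariant under space-time translations, equivariant under $\mathrm{O}(\Ax)$, and continuous under convergence of such flows, and $Q(\lambda\cM)=\lambda Q(\cM)$.
\item $Q$ is a homeomorphism from the centered ovals onto the nonnegative symmetric endomorphisms. Each oval is the product of $\ker Q$ and a compact flow, and $Q=0$ corresponds to the cylinder.
\item Given a unit vector $v\in\Ax$, $Q$ is a homeomorphism from the centered translators with velocity $v$ onto $\{Q\geq 0: Qv=0\}$. The Euclidean factor of such a translator is $\ker Q\cap v^\perp$.
\item Every centered translator is a smooth limit of space-time translates of centered ovals with the same axis.
\end{enumerate}
\end{theorem}

Finally, it will be convenient to describe a mean-convex flow $M_t$ by its arrival time, namely the function $U$ with $M_t=\{U=t\}$. Parabolic rescaling acts by
\begin{equation}
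(\mathcal{R}_\lambda U)(p)=\lambda^{-2}U(\lambda p).
\end{equation}
We equip $C(\R^{n+1})$ with the metrizable topology of locally uniform convergence. Let $\cU\subset C(\R^{n+1})$ be the set of arrival times of ancient $1$-noncollapsed flows that are even in each coordinate and vanish at the origin. If a convex domain is symmetric about the origin and contains a ball of radius $1/H(p)$, then it contains the ball of this radius centered at the origin, so $1/H(p)\leq|p|$. Hence, convex centrally symmetric $1$-noncollapsed flows satisfy
\begin{equation}\label{eq_lip}
|DU(p)|\leq |p|.
\end{equation}
Together with the facts above, this shows that $\cU$ is compact, and that convergence in $\cU$ implies smooth convergence at negative times. The round shrinking cylinders and spheres in $\cU$ have coordinate subspaces as axes, so there are only finitely many of them.

\section{Approximation by ellipsoids and symmetry}\label{sec_sym}

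In this section, we prove Theorem \ref{thm_sym} (symmetry). Fix $k\in\{1,\ldots,n-1\}$, and take $\Ax=\R^k\times\{0\}$ for now. The arrival time of the cylinder is
\begin{equation}
Z(p)=-\frac{p_{k+1}^2+\cdots+p_{n+1}^2}{2(n-k)}.
\end{equation}
For $q\in[0,\infty)^k$ let $O_q$ be the arrival time of the centered oval with $Q=\mathrm{diag}(q)$. By Theorem \ref{thm_BL} (Bamler-Lai) we have $O_0=Z$ and $\mathcal{R}_\lambda O_q=O_{q/\lambda}$, and every element of $\cU$ with blowdown $Z$ is of the form $O_q$. If $O_q$ is independent of $p_i$ then $q_i=0$, and if it is symmetric in $p_1$ and $p_i$ then $q_i=q_1$.

For $\delta\in(0,1)$ and $a\in\{1\}\times[0,1]^{k-1}$ consider the possibly degenerate ellipsoid
\begin{equation}
E_{\delta,a}=\Big\{\sum_{i=1}^{n+1}c_ip_i^2\leq 2(n-k)\Big\},\qquad\textrm{where } c=(\delta a_1,\ldots,\delta a_k,1,\ldots,1).
\end{equation}
For $p\in\partial E_{\delta,a}$, the ball through $p$ with center $((1-c_i)p_i)_{i}$ is contained in $E_{\delta,a}$, since $c_i\leq 1$. Its curvature is a principal curvature at $p$, since $c_n=c_{n+1}=1$. Hence, $E_{\delta,a}$ is $1$-noncollapsed. Let $V_{\delta,a}$ be the arrival time of its flow, normalized by $V_{\delta,a}(0)=0$ and extended continuously by a constant outside of $E_{\delta,a}$. By \eqref{eq_lip} and the stability of level set flow \cite{ES1}, $V_{\delta,a}$ depends continuously on $a$, and for $\delta\to 0$ it converges to $Z$ on the unit ball, uniformly in $a$. If $\lambda_j\to0$, then any sequence $\mathcal{R}_{\lambda_j}V_{\delta_j,a^j}$ subconverges to an element of $\cU$.

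\begin{theorem}[approximation by ellipsoids]\label{thm_ell}
If $q_1=\max_i q_i>0$, then $O_q$ is a limit of a sequence $\mathcal{R}_{\lambda_j}V_{\delta_j,a^j}$ with $\lambda_j\to 0$.
\end{theorem}

\begin{proof}
Set $d(U)=\max_{|p|\leq 1}|U-Z|$. Fix $\eta>0$ such that $d>\eta$ for all round cylinders and spheres in $\cU$ other than $Z$. Then, the compact set
\begin{equation}
\mathcal{C}=\{U\in\cU\,:\, d(\mathcal{R}_\mu U)\leq\eta \textrm{ for all }\mu\geq 1\}
\end{equation}
consists of functions with blowdown $Z$, and hence of ovals $O_{q'}$. Consider the continuous function
\begin{equation}
D_\delta(a,\lambda)=\max_{\lambda\leq\mu\leq 1}d(\mathcal{R}_\mu V_{\delta,a}).
\end{equation}
For small $\delta$ we have $D_\delta(a,1)<\eta$ for all $a$. On the other hand, by Huisken's theorem \cite{Huisken_convex}, applied to the compact factor, $\mathcal{R}_\mu V_{\delta,a}$ converges for $\mu\to 0$ to a cylinder or sphere. This limit differs from $Z$, because $a_1=1$. By compactness of the parameter space there is thus some $\lambda_\delta\in(0,1)$ such that $D_\delta(a,\lambda_\delta)>\eta$ for all $a$.

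\begin{claim}[exit scale]\label{claim_exit}
If $\delta_j\to0$ and $D_{\delta_j}(a^j,\lambda_j)=\eta$, then $\lambda_j\to 0$, and $\mathcal{R}_{\lambda_j}V_{\delta_j,a^j}$ subconverges to some $O_{q'}\in\mathcal{C}$ with $q'\neq0$.
\end{claim}

\begin{proof}
Write $V_j=V_{\delta_j,a^j}$, and choose $\mu_j\in[\lambda_j,1]$ with $d(\mathcal{R}_{\mu_j}V_j)=\eta$. Since $d(V_j)\to 0$, we have $\mu_j\to0$. Along a subsequence, $\mathcal{R}_{\lambda_j}V_j\to U$ and $\mathcal{R}_{\mu_j}V_j\to U'$, and both limits lie in $\mathcal{C}$ by the definition of $D_{\delta_j}$. Since $d(U')=\eta$, the oval $U'$ is not the cylinder. Using Huisken's theorem again, we find $\varrho\in(0,1)$ with $d(\mathcal{R}_\varrho U')>\eta$. This forces $\lambda_j>\varrho\mu_j$ for large $j$. Hence, $U$ is a rescaling of $U'$, which proves the claim.
\end{proof}

Continuing the proof of the theorem, for $i=2,\ldots,k$ we set $t_i=q_i/q_1\in[0,1]$, and define a continuous function on $\mathcal{C}$ by
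\begin{equation}
G_i(O_{q'})=q_i'-t_iq_1'.
\end{equation}
We extend $G_i$ continuously to $C(\R^{n+1})$ by Tietze's theorem. If $a_i=0$, then $V_{\delta,a}$ is independent of $p_i$, and elements of $\mathcal{C}$ with this property satisfy $G_i\leq 0$. If $a_i=1$, then $V_{\delta,a}$ is symmetric in $p_1$ and $p_i$, and elements of $\mathcal{C}$ with this property satisfy $G_i\geq0$. Given $\eps>0$, Claim \ref{claim_exit} (exit scale) thus shows that for all small $\delta$ we have
\begin{equation}
(2a_i-1)\,G_i(\mathcal{R}_\lambda V_{\delta,a})>-\eps\qquad\textrm{whenever } a_i\in\{0,1\}\textrm{ and } D_\delta(a,\lambda)=\eta.
\end{equation}
Fix such a $\delta$. On the box of all $(a_2,\ldots,a_k,\lambda)\in[0,1]^{k-1}\times[\lambda_\delta,1]$ consider $F_1=\eta-D_\delta$ and
\begin{equation}
F_i=G_i(\mathcal{R}_\lambda V_{\delta,a})+(2a_i-1)\big(\eps+\Lambda|F_1|\big),\qquad i=2,\ldots,k.
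\end{equation}
By compactness, for $\Lambda$ large enough $F_i$ is negative on $\{a_i=0\}$ and positive on $\{a_i=1\}$. Moreover, $F_1$ is negative on $\{\lambda=\lambda_\delta\}$ and positive on $\{\lambda=1\}$. By the Poincar\'e-Miranda theorem these $k$ functions have a common zero. There, we have $D_\delta=\eta$ and $|G_i|\leq\eps$ for all $i$. Sending $\eps\to0$ and $\delta\to 0$, the claim yields a limit $O_{q'}$ with $q'\neq0$ and $q_i'=t_iq_1'$. Since $O_q$ is a rescaling of $O_{q'}$, this proves the theorem.
\end{proof}

In the following, $\nu$ denotes the outward unit normal.

\begin{corollary}[ordered axes]\label{cor_order}
On every oval $O_q$, each of the functions
\begin{equation}
\rho_{ij}=p_ip_j(p_i\nu_j-p_j\nu_i)
\end{equation}
is either everywhere nonnegative or everywhere nonpositive. If $i\leq k<j$, then it is nonnegative.
\end{corollary}

\begin{proof}
For $q=0$ this is clear. Otherwise, after permuting the first $k$ coordinates, Theorem \ref{thm_ell} (approximation by ellipsoids) applies. It thus suffices to show that $\rho_{ij}\geq 0$ along the flow of $E_{\delta,a}$ whenever $c_i\leq c_j$. If $c_i=0$, then $\nu_i=0$, and $p_j\nu_j\geq 0$ by convexity and symmetry. If $c_i>0$, we work on the compact factor. The function $f=p_i\nu_j-p_j\nu_i$ solves $\partial_tf=\Delta f+|A|^2f$, vanishes on $\{p_ip_j=0\}$, and is initially a positive multiple of $(c_j-c_i)p_ip_j$. The assertion follows from the maximum principle in each quadrant.
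\end{proof}

We can now prove the symmetry theorem, in the following more precise form.

\begin{theorem}[symmetry and axis]\label{thm_sym_axis}
Every $u\in\cS$ is invariant under the stabilizer of $D^2u(0)$ in $\mathrm{O}_n$. Moreover, $\Ax^\perp$ is contained in the eigenspace of the largest eigenvalue of $D^2u(0)$.
\end{theorem}

\begin{proof}
Let $\cM$ be the flow of the graph of $u$, and let $N\subset\R^n$ be the orthogonal complement of $\ker D^2u(0)$. By Theorem \ref{thm_BL} (Bamler-Lai) we have $N=\mathrm{range}\,Q(\cM)\oplus\Ax^\perp$, and there are centered ovals $\cM^\alpha$ and points $(p^\alpha,t^\alpha)$, indexed by $\alpha\in\mathbb{N}$, such that
\begin{equation}
\cM^\alpha+(p^\alpha,t^\alpha)\to\cM\qquad\mathrm{and}\qquad Q(\cM^\alpha)\to Q(\cM).
\end{equation}
Choose orthonormal eigenbases of $Q(\cM^\alpha)$, and complete them by a fixed orthonormal basis of $\Ax^\perp$. After passing to a subsequence, these bases converge, and the signs in Corollary \ref{cor_order} (ordered axes) are independent of $\alpha$. The limiting basis contains a basis of $N$.

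Let $e=\lim e^\alpha$ be a member of this basis of $N$. By convexity and reflection symmetry, on the translated ovals we have
\begin{equation}
\langle p-p^\alpha,e^\alpha\rangle\langle\nu,e^\alpha\rangle\geq0.
\end{equation}
If $\langle p^\alpha,e^\alpha\rangle\geq c>0$ along a subsequence, then in the limit we get $\langle\nu,e\rangle\leq0$ at the point of the graph that lies above $\frac{c}{2}e$. This contradicts the strict convexity of $u$ on $N$. Arguing in the same way with $-e$, we see that $\langle p^\alpha,e^\alpha\rangle\to0$.

Consequently, in the corresponding coordinates on $N$, the function $u$ is even in each $x_i$, and $x_ix_jR_{ij}$ does not change sign, where
\begin{equation}
R_{ij}=x_iu_j-x_ju_i.
\end{equation}
In particular, $D^2u(0)$ is diagonal, say with entries $\kappa_i$, and
\begin{equation}
R_{ij}=(\kappa_j-\kappa_i)x_ix_j+O(|x|^4).
\end{equation}
If $x_i$ is a coordinate on $\mathrm{range}\,Q(\cM)$ and $x_j$ is a coordinate on $\Ax^\perp$, then $x_ix_jR_{ij}\geq 0$, so $\kappa_i\leq\kappa_j$. Together with the $\mathrm{O}(\Ax^\perp)$-invariance, this proves the second assertion.

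Suppose now that $\kappa_i=\kappa_j$, but that $R_{ij}$ does not vanish identically. Then, the first nonzero homogeneous term $P$ of its Taylor series has degree at least four. It is harmonic, since $R_{ij}$ solves the linearized equation, whose principal part at the origin is the Laplacian. Hence, $P$ is orthogonal to $x_ix_j$ on the unit sphere. This is impossible, since $x_ix_jP$ does not change sign. Thus $R_{ij}\equiv0$. These rotations, the coordinate reflections, and the orthogonal transformations of $\ker D^2u(0)$ generate the stabilizer of $D^2u(0)$. This proves the first assertion.
\end{proof}

Since $\dim\Ax^\perp\geq2$, and since every symmetry of $u$ preserves $D^2u(0)$, Theorem \ref{thm_sym} (symmetry) follows.

\section{Approximation over truncated balls}\label{sec_trunc}

In this section, we fix $l\geq1$ and $m\geq2$ with $l+m=n$. We view $\mathrm{O}_l\times\mathrm{O}_m$-invariant functions of $x=(x',x'')$ as functions of
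\begin{equation}
s=|x'|\qquad\mathrm{and}\qquad r=|x''|.
\end{equation}
For $\sigma\geq0$, let $u^\sigma\in\cS$ be the translator with $\Ax^\perp=\{0\}\times\R^m$ for which $Q$ is $\sigma$ times the projection onto $\R^l$. Note that $u^0=B_m(r)$.

\begin{lemma}[invariant translators]\label{lem_class}
The space $\cS^{l,m}$ consists of the bowl $B_n$ and the functions $u^\sigma$, and $\sigma\mapsto u^\sigma$ is a homeomorphism from $[0,\infty)$ onto $\cS^{l,m}\setminus\{B_n\}$. Its only element with $\kappa=0$ is $u^0$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm_BL} (Bamler-Lai) and Theorem \ref{thm_sym_axis} (symmetry and axis), each $u^\sigma$ belongs to $\cS^{l,m}\setminus\{B_n\}$. Conversely, let $u\in\cS^{l,m}$. If $\kappa(u)=1/n$, then $u$ is radial, so $u=B_n$. Otherwise, $\Ax^\perp$ is a nontrivial $\mathrm{O}_m$-invariant subspace of $\{0\}\times\R^m$, and hence equal to it. Since $Q$ commutes with $\mathrm{O}_l$ and annihilates $e_{n+1}$, we get $u=u^\sigma$ for some $\sigma$. The remaining assertions follow from part (iii) of Theorem \ref{thm_BL}, because $\kappa(u)=0$ means that $u$ splits off $\R^l$.
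\end{proof}

\subsection{The Dirichlet problem}
Recall the truncated balls $\Omega_{a,b}$ from \eqref{eq_trunc}.

\begin{proposition}[solutions over truncated balls]\label{prop_dir}
For $a\geq b>0$ there is a unique solution $u\in C^\infty(\Omega_{a,b})\cap C(\overline\Omega_{a,b})$ of \eqref{eq_trans} that is constant on the boundary and vanishes at the origin. It is $\mathrm{O}_l\times\mathrm{O}_m$-invariant, depends continuously on $(a,b)$, and satisfies
\begin{equation}\label{eq_mono}
0\leq \frac{u_s}{s}\leq \frac{u_r}{r}.
\end{equation}
Moreover, we have
\begin{equation}\label{eq_bounds}
B_n(r)\leq u\leq B_m(b)\ \textrm{ in }\Omega_{a,b},\qquad\mathrm{and}\qquad u(x)\leq B_m(|x|)\ \textrm{ for } |x|\leq b.
\end{equation}
\end{proposition}

Geometrically, \eqref{eq_mono} says that $u$ is nondecreasing in $s$ and in $r$, and also along circles about the origin, traversed from the $s$-axis to the $r$-axis.

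\begin{proof}
We exhaust $\Omega_{a,b}$ by the smooth convex domains
\begin{equation}
\Omega^j=\big\{(|x|/a)^{2j}+(r/b)^{2j}<1\big\}.
\end{equation}
On $\Omega^j$ there is a unique solution $v\leq0$ with zero boundary values, and it is smooth up to the boundary \cite{Serrin}, \cite[Section 5]{Wang}. Comparison with the bowl gives $v\geq-B_n(a)$. Choose $\eps\in(0,\pi/2)$ with $\log\sin\eps\leq-B_n(a)$. If $d$ denotes the distance from a supporting hyperplane of $\Omega^j$, then the grim reaper $\log\sin\eps-\log\sin(d+\eps)$ is a lower barrier for $v$ in $\Omega^j\cap\{d<\pi/2-\eps\}$. Hence, $|Dv|\leq\cot\eps$ on the boundary, and thus everywhere. Sending $j\to\infty$ and adding a constant, we obtain $u$. Uniqueness follows from the comparison principle. Together with the Lipschitz bound, it implies invariance and continuous dependence.

On $\partial\Omega^j$ the gradient of $v$ is a nonnegative combination of $x$ and $(0,x'')$. Applying the maximum principle to $v_1$ in $\{x_1>0\}$, and to $x_1v_n-x_nv_1$ in $\{x_1>0,\,x_n>0\}$, we see that these functions are nonnegative there. This gives \eqref{eq_mono}.

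Finally, consider $f(r)=u(0,r)$. On $\{s=0\}$ equation \eqref{eq_trans} reads
\begin{equation}
(\arctan f')'+(m-1)\frac{f'}{r}+l\,u_{ss}=1,
\end{equation}
and by \eqref{eq_mono} we have $0\leq u_{ss}\leq f'/r$ there. Hence,
\begin{equation}
(\arctan f')'+(m-1)\frac{f'}{r}\leq 1\leq(\arctan f')'+(n-1)\frac{f'}{r}.
\end{equation}
The function $\arctan f'-\arctan B_m'$ thus vanishes at $r=0$ and is decreasing wherever it is positive, so $f'\leq B_m'$. In the same way, $f'\geq B_n'$. Since \eqref{eq_mono} gives $f(r)\leq u$, and $u(x)\leq f(|x|)$ for $|x|\leq b$, and since the boundary value of $u$ is $f(b)$, this proves \eqref{eq_bounds}.
\end{proof}

For $R\geq 4$ and $\theta\in(0,1]$, we denote by $u^{R,\theta}$ the solution with the parameters
\begin{equation}\label{eq_param}
a=R/\theta\qquad\mathrm{and}\qquad b=(1+\theta)R/2.
\end{equation}
Note that $a$ is strictly decreasing in $\theta$, while $b$ is strictly increasing, and that $u^{R,1}=B_n$.

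\begin{lemma}[long domains]\label{lem_long}
For every fixed $R$ we have $\lim_{\theta\to0}\kappa(u^{R,\theta})=0$.
\end{lemma}

\begin{proof}
By \eqref{eq_bounds}, along any sequence $\theta_j\to 0$ we can pass to a subsequential limit $\bar u$ on $\{r<R/2\}$, with $0\leq\bar u\leq B_m(R/2)$. As $s\to\infty$, the function $\bar u$ increases to a radial solution on an $m$-dimensional ball, namely to $B_m(r)+c$ for some constant $c$. The upper bound forces $c\leq0$. Hence, $\bar u(s,0)=0$ for all $s$, and in particular $\kappa(\bar u)=0$.
\end{proof}

\subsection{Entire limits}
By \eqref{eq_bounds}, any sequence $u^{R_j,\theta_j}$ with $R_j\to\infty$ subconverges to an entire solution. We do not know whether the functions $u^{R,\theta}$ are convex, so we will identify the limit through its blowdown.

\begin{proposition}[noncollapsing of limits]\label{prop_noncoll}
If $R_j\to\infty$ and $u^{R_j,\theta_j}\to u$, then $u\in\cS^{l,m}$.
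\end{proposition}

\begin{proof}
The limit is invariant and satisfies \eqref{eq_mono}, so $Du(0)=0$ and $\kappa(u)\leq1/n$. By Theorem \ref{thm_BL} (Bamler-Lai), it suffices to show that the flow $M_t=\mathrm{graph}(u+t)$ has a multiplicity-one cylinder as a tangent flow at $-\infty$.

Over each orthant of $\R^n$ the function $u$ is monotone in every variable. Hence, $M_t$ has bounded area ratios. By Huisken's monotonicity formula \cite{Huisken_mono}, there is a tangent flow $\sqrt{-t}\,\Sigma$ at $-\infty$, where $\Sigma$ is a nonzero integral varifold that is stationary for the Gaussian area. It is invariant under $\mathrm{O}_l\times\mathrm{O}_m$, and under translations in the vertical coordinate $z$, because $M_t$ is a translator. By \eqref{eq_bowl} and \eqref{eq_bounds}, on its support we have
\begin{equation}\label{eq_spt}
r^2\leq2(n-1)\qquad\mathrm{and}\qquad s^2+r^2\geq2(m-1)>0.
\end{equation}
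The monotonicity of $u$ in $s$ and $r$ has two further consequences.
\begin{enumerate}[(a)]
\item There are no two points in $\operatorname{spt}\Sigma$ with $s_1<s_2$ and $r_1<r_2$. Indeed, by vertical invariance we could arrange that $z_1>z_2$, which is impossible on the approximating graphs.
\item Let $\mu$ be the measure on $\{(s,r,z):s,r>0\}$ obtained by pushing forward the weight of $\Sigma$ and dividing by the volume of the orbits. Let $\pi$ be the orthogonal projection along $(1,1,-1)$. Then $\mu(G)\leq\sqrt3\,\mathcal{H}^2(\pi(G))$ for every open set $G$. Indeed, the unit normals of the approximating surfaces in $(s,r,z)$-space lie in a fixed octant, so $\pi$ is injective on them and has Jacobian at least $1/\sqrt3$.
\end{enumerate}
Both properties pass to tangent cones of $\Sigma$. Since $\sqrt3<2$, property (b) shows that each of the planar tangent cones found below has multiplicity one, so that the point in question is regular by Allard's theorem \cite{Allard}. We distinguish three types of points in the support.

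At a point with $s,r>0$, every tangent cone is the product of $\R^{n-1}$ and a finite union of rays in the $(s,r)$-plane. By (a), there is at most one ray in the closed upper left quadrant, at most one in the closed lower right quadrant, and no other. By stationarity the cone is a hyperplane.

Next, consider a point with $r=0$ and $s=s_0$. Since $m\geq2$, the set $\{r=0\}$ carries no mass, so by (a) the support is contained in $\{s\leq s_0\}$. Every tangent cone at this point thus lies in a halfspace, and hence is supported on its boundary.

Finally, if the support meets $\{s=0\}$, let $r_0$ be the largest value of $r$ on this intersection. By (a), the support is contained in $\{r\leq r_0\}$, so the same halfspace argument applies at $(s,r)=(0,r_0)$. In particular, the support contains points with $s>0$ and $r$ arbitrarily close to $r_0$. By (a), it therefore contains no point with $s=0$ and $r<r_0$.

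We have shown that $\Sigma$ is a smooth embedded shrinker of multiplicity one. By local regularity \cite{White_reg} the convergence is smooth, so $\Sigma$ has $H\geq0$. By \cite[Theorem 0.17]{CM_generic}, a complete embedded shrinker with $H\geq 0$ and polynomial volume growth is a hyperplane, a sphere or a cylinder. Since $\Sigma$ contains vertical lines, and misses the origin by \eqref{eq_spt}, it is a cylinder. This proves the proposition.
\end{proof}

\begin{theorem}[approximation over truncated balls]\label{thm_approx}
Given any $u\in\cS^{l,m}$ and any sequence $R_j\to\infty$, there are $\theta_j\in(0,1]$ such that $u^{R_j,\theta_j}\to u$. Moreover, $\cS^{l,m}$ is compact, and $\kappa(\cS^{l,m})=[0,1/n]$.
\end{theorem}

\begin{proof}
We measure distances in $C^0(\{|x|\leq 1\})$. By precompactness and analyticity, convergence of a sequence $u^{R_j,\theta_j}$ in this norm is equivalent to locally smooth convergence.

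For $u=B_n$ take $\theta_j=1$. For $u=u^0$, use Lemma \ref{lem_long} (long domains) to choose $\theta_j$ with $\kappa(u^{R_j,\theta_j})\to0$. By Proposition \ref{prop_noncoll} (noncollapsing of limits) and Lemma \ref{lem_class} (invariant translators), this sequence converges to $u^0$.

Suppose now that the assertion fails for some $u^\sigma$ with $\sigma>0$. After passing to a subsequence, the curves
\begin{equation}
\Gamma_j=\{u^{R_j,\theta}:0<\theta\leq1\}
\end{equation}
then stay a definite distance away from $u^\sigma$. The set $\mathcal{L}$ of all their subsequential limit points is a compact subset of $\cS^{l,m}\setminus\{u^\sigma\}$. By Lemma \ref{lem_class} (invariant translators), the set
\begin{equation}
\mathcal{L}_-=\mathcal{L}\cap\{u^{\sigma'}:\sigma'<\sigma\}=\mathcal{L}\cap\{u^{\sigma'}:\sigma'\leq\sigma\}
\end{equation}
is open and closed in $\mathcal{L}$. Hence, $\mathcal{L}_-$ and $\mathcal{L}\setminus\mathcal{L}_-$ have disjoint open neighborhoods, and for large $j$ these cover $\Gamma_j$. Both neighborhoods meet $\Gamma_j$, because $u^0\in\mathcal{L}_-$ and $B_n\in\mathcal{L}\setminus\mathcal{L}_-$ are limits along the whole sequence. This contradicts the connectedness of $\Gamma_j$.

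In particular, every $u\in\cS^{l,m}$ satisfies $0\leq u(x)\leq B_m(|x|)$, and compactness follows from a diagonal argument and Proposition \ref{prop_noncoll} (noncollapsing of limits). Finally, by Lemma \ref{lem_long} (long domains) the function $\kappa$ takes every value in $(0,1/n]$ on each $\Gamma_j$, and hence also on $\cS^{l,m}$.
\end{proof}

\section{Counting critical points}\label{sec_crit}

In this section, we conclude the proofs. Let $u$ and $\tilde u$ be $\mathrm{O}_l\times\mathrm{O}_m$-invariant solutions of \eqref{eq_trans} on a connected invariant domain, and suppose that $w=u-\tilde u$ is not constant. Restricting to the plane spanned by $e_1$ and $e_n$, we view $w$ as an analytic function of $(s,r)\in\R^2$ that is even in both variables. Its critical points correspond to the critical orbits of $w$ in $\R^n$. It satisfies
\begin{equation}\label{eq_w}
A^{\alpha\beta}w_{\alpha\beta}+\frac{l-1}{s}w_s+\frac{m-1}{r}w_r+B^\alpha w_\alpha=0,\qquad A^{\alpha\beta}=\delta_{\alpha\beta}-\frac{u_\alpha u_\beta}{1+|Du|^2},
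\end{equation}
where $\alpha,\beta\in\{s,r\}$, and where the coefficients $B^\alpha$ are analytic.

\begin{lemma}[local structure]\label{lem_local}
Let $\xi$ be a critical point of $w$ in the plane, and let $P$ be the first nonzero homogeneous term, of degree $d\geq2$, in the Taylor series of $w-w(\xi)$ at $\xi$. Then, $P$ is a product of $d$ pairwise nonproportional real linear forms. In particular, $\xi$ is an isolated zero of $Dw$, of index $1-d$.
\end{lemma}

\begin{proof}
We consider the terms of lowest order in \eqref{eq_w}. If $\xi$ is not on an axis, then $A^{\alpha\beta}(\xi)P_{\alpha\beta}=0$, so $P$ is harmonic after a linear change of variables.

If $\xi=(s_0,0)$ with $s_0\neq0$, then $P$ is even in $r$, and
\begin{equation}
A^{ss}(\xi)P_{ss}+P_{rr}+\frac{m-1}{r}P_r=0.
\end{equation}
After stretching the first variable, $P$ is thus a zonal harmonic on $\R\times\R^m$. It is given by a Gegenbauer polynomial, and has $d$ simple zeros on the open half circle. Points on the other axis are treated in the same way.

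If $\xi=0$, then $P$ is an $\mathrm{O}_l\times\mathrm{O}_m$-invariant harmonic polynomial on $\R^n$. On the unit circle it is a Jacobi polynomial of degree $d/2$ in $s^2-r^2$, and thus has $d/2$ simple zeros in each open quadrant.

In all cases $P$ has $2d$ simple zeros on the unit circle, which gives the factorization. It follows that $|DP(y)|\geq c|y|^{d-1}$, so $\xi$ is isolated and has the same index as $DP$. On the unit circle, the components of $DP$ in the polar frame are $(d\cdot P,\partial_\varphi P)$. This vector crosses the second axis exactly $2d$ times, always clockwise. Since the frame itself turns once, the index is $1-d$.
\end{proof}

The next proposition is the reason for working with truncated balls.

\begin{proposition}[only one critical point]\label{prop_crit}
Let $0<\tilde\theta<\theta\leq1$, and suppose that $w=u^{R,\theta}-u^{R,\tilde\theta}$ is not constant. Then, the origin is the only critical point of $w$ in the intersection of the two domains, and it has index $-1$.
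\end{proposition}

\begin{proof}
Write $u=u^{R,\theta}$ and $\tilde u=u^{R,\tilde\theta}$. By \eqref{eq_param} the parameters satisfy $\tilde b<b\leq a<\tilde a$, so the intersection of the domains is $\Omega_{a,\tilde b}$. Consider the closed convex set
\begin{equation}
K=\{(s,r)\,:\, s\geq0,\ 0\leq r\leq\tilde b,\ s^2+r^2\leq a^2\}.
\end{equation}
Let $\gamma\subset\partial K$ be the curve that starts at $(a,0)$, follows the circle of radius $a$ up to height $\tilde b$, and then runs horizontally to $(0,\tilde b)$. The points of $K\setminus\gamma$, including those on the axes, correspond to interior points of $\Omega_{a,\tilde b}$.

On the circular part of $\gamma$ the function $u$ is constant, while $\tilde u$ is nondecreasing by \eqref{eq_mono}. On the horizontal part $\tilde u$ is constant, while $u$ is nonincreasing, again by \eqref{eq_mono}. Hence,
\begin{equation}\label{eq_key}
w\textrm{ is nonincreasing along }\gamma.
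\end{equation}
Let $c\in\R$. By the maximum principle, every component of $K\cap\{w>c\}$ meets $\gamma$. By \eqref{eq_key}, the set $\gamma\cap\{w>c\}$ is an interval. So $K\cap\{w>c\}$ is connected. Since it is relatively open in the disc $K$, its intersection with the interior of $K$ is connected as well. The same holds for $\{w<c\}$.

Suppose now that $\xi\in K\setminus\gamma$ is a critical point, where in the case $\xi=0$ we assume in addition that $d\geq4$. Set $c=w(\xi)$. By Lemma \ref{lem_local} (local structure), near $\xi$ the set $K$ is divided into sectors on which $w-c$ has alternating signs. There are $2d\geq4$ sectors if $\xi$ is in the interior of $K$, there are $d+1\geq3$ sectors if $\xi\neq 0$ is on an axis, and there are $d/2+1\geq3$ sectors if $\xi=0$.

Take three consecutive sectors, say with signs $+,-,+$; the other case is symmetric. By connectedness, there is a Jordan curve through $\xi$ that leaves $\xi$ through the first sector, returns through the third, and lies in $\mathrm{int}(K)\cap\{w>c\}$ except for the point $\xi$. If $\xi\in\partial K$, then this curve encloses the middle sector. If $\xi\in\mathrm{int}(K)$, then there is a negative sector on each side of the curve, so it again encloses one. In either case, $w$ has a local minimum in the enclosed region, which contradicts the strong maximum principle.

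Hence, the origin is the only critical point. Its degree $d$ is even and less than four, so its index is $-1$.
\end{proof}

We can now pass to the limit.

\begin{proof}[Proof of Theorem \ref{thm_comp} (comparison)]
Let $u,\tilde u\in\cS^{l,m}$ be distinct, so that $w=u-\tilde u$ is not constant. Fix a sequence $R_j\to\infty$. By Theorem \ref{thm_approx} (approximation over truncated balls) there are $\theta_j$ and $\tilde\theta_j$ such that
\begin{equation}
w_j=u^{R_j,\theta_j}-u^{R_j,\tilde\theta_j}\to w
\end{equation}
locally smoothly. For large $j$ the function $w_j$ is not constant, so Proposition \ref{prop_crit} (only one critical point) applies to $w_j$ or to $-w_j$. In the plane, these two gradients have the same indices.

Let $\xi$ be a critical point of $w$ in the plane, of degree $d\geq2$. By Lemma \ref{lem_local} (local structure), on a small circle about $\xi$ the vector field $Dw$ does not vanish, and has winding number $1-d\leq-1$. For large $j$ the field $Dw_j$ has the same winding number. By the proposition, this number is $0$ if $\xi\neq0$, and $-1$ if $\xi=0$. Therefore, $\xi=0$ and $d=2$. We have thus shown that
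\begin{equation}
Du\neq D\tilde u\ \textrm{ on }\R^n\setminus\{0\},\qquad\mathrm{and}\qquad D^2u(0)\neq D^2\tilde u(0).
\end{equation}
Since $\kappa$ determines the Hessian at the tip of an element of $\cS^{l,m}$, it is injective. By Theorem \ref{thm_approx} (approximation over truncated balls) it is a continuous bijection from a compact space onto $[0,1/n]$, and hence a homeomorphism.

Finally, along each axis $Dw$ is tangent to the axis, by symmetry. So the derivative of $w$ along each open half axis never vanishes. Its sign is determined by $D^2w(0)$, which is traceless. This gives the asserted monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_uniq} (uniqueness)]
Both functions are invariant under translations along the kernel of their common Hessian. After splitting off this factor, we can assume that the Hessian is positive definite. If it is a multiple of the identity, then by Theorem \ref{thm_sym} (symmetry) both functions are radial, and hence equal to the bowl. Otherwise, after a rotation, the eigenspaces of the smaller and the larger eigenvalue are $\R^l\times\{0\}$ and $\{0\}\times\R^m$, respectively. Theorem \ref{thm_sym} (symmetry) then gives $m\geq2$ and $u,\tilde u\in\cS^{l,m}$, and Theorem \ref{thm_comp} (comparison) gives $u=\tilde u$.
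\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_three} (three-convex translators)]
Uniform three-convexity passes to the tangent flow at $-\infty$, so $\dim\Ax\leq2$. By Theorem \ref{thm_sym_axis} (symmetry and axis), the largest eigenvalue of $D^2u(0)$ has multiplicity at least $n-1$, and after a rotation we have $u\in\cS^{1,n-1}$. The assertion now follows from Theorem \ref{thm_comp} (comparison).
\end{proof}

\end{document}
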